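\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title[ABP estimates with the optimal exponent]{Aleksandrov--Bakelman--Pucci estimates with the optimal exponent for nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Aleksandrov--Bakelman--Pucci estimates with the optimal integrability exponent for non-divergence form operators of stable type with measurable coefficients. For operators of order one the estimate holds with the $L^p$-norm for every $p>n$, in $\R^n$ and on compact normal homogeneous spaces. For orders $\sigma\in(1,2)$ it holds with the $L^n$-norm for cylindrical operators in every dimension, and for all stable operators in the plane. In $\R^n$ the coefficients enter only through a determinant, so the kernels may be singular and degenerate. In higher dimensions, the area formula for the gradient map is replaced by counting the dimension of a space of holomorphic functions or sections.
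\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Aleksandrov--Bakelman--Pucci (ABP) estimate for nonlocal equations. In its classical form \cite[Chapter 9]{GT01}, it says that if $\operatorname{tr}(\mathsf A(x)D^2u)\le f$ in $\Omega\subset\R^n$ and $u\ge0$ on $\partial\Omega$, then
\begin{equation}\label{eq:classical}
\sup_\Omega u_-\le C(n)\diam(\Omega)\,\big\|f_+/(\det \mathsf A)^{1/n}\big\|_{L^n(\Omega)}.
\end{equation}
Cabr\'e \cite{Cab97} obtained a counterpart on manifolds with nonnegative curvature. For nonlocal operators, Caffarelli and Silvestre \cite{CS09} in $\R^n$ and Kim, Kim, and Lee \cite{KKL21} on manifolds work with a substitute, in which the integral is replaced by a Riemann sum of local suprema of $f$. The authors of \cite{KKL21} name the estimate with the $L^n$-norm as the one they would most like to have, and note that it is missing already in $\R^n$.

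Integral estimates are known for the kernels $(y^T\mathsf A(x)y)|y|^{-n-\sigma-2}$, for which the equation is a second order equation for a Riesz potential of $u$. For this class, Guillen and Schwab \cite{GS12} proved a bound involving both $\|f\|_{L^n}$ and $\|f\|_{L^\infty}$, and Kitano \cite{Kit22a,Kit22b} removed the $L^\infty$-norm. On the other hand, Jiang and Xu \cite{JX26} recently showed that in the full class $\mathcal L_0$ of \cite{CS09} no $L^p$-estimate holds with $p<\infty$. Their kernel is not homogeneous in the jump variable. It is therefore natural to ask for \eqref{eq:classical} in the class of homogeneous kernels, that is, for operators of stable type. Our aim is to prove such estimates with the best possible exponent.

\subsection{Nonlocal operators of stable type}

Let $n\ge2$ and $1\le\sigma<2$, and let $M$ be $\R^n$ or a compact $n$-dimensional Riemannian manifold. For $\theta\in T_xM$ we set
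\[
D_\theta u(x)=c_\sigma\int_0^\infty\frac{u(\exp_x t\theta)+u(\exp_x(-t\theta))-2u(x)}{t^{1+\sigma}}\,\d t,
\]
where $c_\sigma$ is chosen so that $D_\theta$ has the symbol $-|\theta\cdot\xi|^\sigma$ in $\R^n$. In particular $c_1=1/\pi$. We consider the operators
\begin{equation}\label{eq:L}
Lu(x)=\int_{|\theta|=1}D_\theta u(x)\,a_x(\d\theta),
\end{equation}
where each $a_x$ is a finite positive measure on the unit sphere of $T_xM$. No continuity in $x$ is assumed. On a manifold the jumps follow geodesics, as in \cite{AE00}.

In $\R^n$, the measures $a(x,\theta)\,\d\theta$ with bounded positive densities give the scale invariant members of $\mathcal L_0$. The measures $\sum_i a_i(x)\delta_{e_i}$ give the \emph{cylindrical operators}
\[
L=-\sum_{i=1}^n a_i(x)(-\partial_i^2)^{\sigma/2},
\]
whose kernels are singular; see \cite{BC10} for operators of this kind. The linear operators that define the fractional Monge--Amp\`ere operator of \cite{CC15} are also of the form \eqref{eq:L}.

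The role of $(\det\mathsf A)^{1/n}$ is played by
\[
\J(a)=\left(\frac1{n!}\int|\det(\theta_1,\dots,\theta_n)|^\sigma\,a(\d\theta_1)\cdots a(\d\theta_n)\right)^{1/n}.
\]
For a cylindrical operator it equals $(a_1\cdots a_n)^{1/n}$. For $\sigma=2$ it would equal $(\det\int\theta\otimes\theta\,\d a)^{1/n}$. We always assume that $\J(a_x)$ is positive and measurable in $x$.

\subsection{Main results}

In the next three theorems $\Omega\subset M$ is a bounded open set, $f$ is measurable, and $u\in C^2(\Omega)$ is a bounded continuous function on $M$ such that
\begin{equation}\label{eq:problem}
Lu\le f\quad\text{a.e. in }\Omega,\qquad u\ge0\quad\text{in }M\setminus\Omega.
\end{equation}
The \emph{contact set} is
\[
A=\{x\in\Omega:\ u(x)<0\text{ and }D_\theta u(x)\ge0\text{ for all }\theta\in\Sigma\}.
\]
Here $\Sigma$ is the unit sphere, except in Theorem \ref{thm:sigma} (i), where $\Sigma=\{e_1,\dots,e_n\}$.

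\begin{theorem}[ABP estimate of order one]\label{thm:one}
Let $M=\R^n$, $\sigma=1$, and $n<p<\infty$. For every operator \eqref{eq:L},
\[
\sup_\Omega u_-\le C\Big(\frac1n-\frac1p\Big)^{-2}\diam(\Omega)^{1-n/p}\,\big\|f_+/\J(a_x)\big\|_{L^p(A)}.
\]
At the endpoint $p=n$ we have, for all $t>0$,
\[
|\{u<-t\}|\le C\diam(\Omega)^n\exp\Big(-\frac{t}{C\|f_+/\J(a_x)\|_{L^n(A)}}\Big).
\]
The constant $C$ depends only on $n$.
\end{theorem}

For $\sigma>1$ the $L^n$-norm itself controls the supremum.

\begin{theorem}[ABP estimate with the $L^n$-norm]\label{thm:sigma}
Let $M=\R^n$ and $1<\sigma<2$. Assume that either
\begin{enumerate}[(i)]
\item $L$ is cylindrical, or
\item $n=2$ and $L$ is any operator \eqref{eq:L}.
\end{enumerate}
Then
\[
\sup_\Omega u_-\le\frac{C}{\sigma-1}\diam(\Omega)^{\sigma-1}\,\big\|f_+/\J(a_x)\big\|_{L^n(A)},
\]
where $C$ depends only on $n$.
\end{theorem}

The constant stays bounded as $\sigma\to2$, and the inequality then takes the form \eqref{eq:classical}.

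The method for order one also works on curved spaces. A \emph{compact normal homogeneous space} is a quotient $G/H$ of a compact connected Lie group by a closed subgroup, with the metric induced by a bi-invariant metric on $G$. These manifolds have nonnegative sectional curvature. They include flat tori, compact Lie groups, and the symmetric spaces of compact type.

\begin{theorem}[ABP estimate on homogeneous spaces]\label{thm:manifold}
Let $M$ be a compact normal homogeneous space, $\sigma=1$, and $n<p<\infty$. Assume that $\J(a_x)\ge\lambda>0$ and that $a_x$ has total mass at most $\Lambda$. There is $\varepsilon_0=\varepsilon_0(n)\in(0,1)$ such that if $|\Omega|\le\varepsilon_0(\lambda/\Lambda)^n|M|$, then
\[
\sup_\Omega u_-\le\frac{C\diam(M)}{\lambda}\left(\frac1{|M|}\int_\Omega f_+^p\,\d V\right)^{1/p},
\]
where $C$ depends only on $n$ and $p$.
\end{theorem}

Neither the injectivity radius nor an upper curvature bound appears in this statement. Our last result shows that the exponents in Theorems \ref{thm:one} and \ref{thm:sigma} cannot be lowered, even for uniformly elliptic operators.

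\begin{theorem}[Optimality]\label{thm:sharp}
Let $M=\R^n$ and $\Omega=B_1$. In each of the following cases there is no constant $C$ such that \eqref{eq:problem} implies $\sup u_-\le C\|f\|_{L^p(B_1)}$.
\begin{enumerate}[(i)]
\item $\sigma=1$, $1\le p\le n$, and $L=-(-\Delta)^{1/2}$.
\item $1<\sigma<2$, $1\le p<n$, and $L$ is a suitable operator depending on $n$, $\sigma$, $p$. It can be chosen cylindrical with $1\le a_i(x)\le\Lambda$, or with a density $1\le a(x,\theta)\le\Lambda$, for some $\Lambda<\infty$.
\end{enumerate}
\end{theorem}

Let us comment on the proofs and on the origin of the ideas. None of the proofs uses the convex envelope. An ABP estimate without convexity has also been obtained recently, for local and kinetic equations, by an entropy argument along the heat flow; see \cite{LMM26}. The exponent given by that argument grows with the ellipticity ratio.

For $\sigma=1$ we use that $D_\theta$ is the Dirichlet-to-Neumann map of a complexified geodesic. We count the eigenfunctions of the Laplacian below a high frequency by means of a weighted Bergman kernel, and we bound this kernel by the volume of a convex body defined by $\theta\mapsto D_\theta u(x)$. The count follows Berman's proof of the local holomorphic Morse inequalities \cite{Ber04,Ber09}. Volumes of convex bodies appear as densities of complex Monge--Amp\`ere measures on $\R^n$ in the work of Bedford and Taylor \cite{BT86}. The final iteration is of the type used by Ko{\l}odziej \cite{Kol98}.

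Theorem \ref{thm:sigma} (i) rests on an inequality for products of arbitrary weighted graphs, Theorem \ref{thm:graphs}. We prove it by realizing each graph as the dual graph of a degenerating algebraic curve, as in \cite{Bak08}, and counting sections on the product of the curves. Both dimension counts were influenced by the polynomial method in the multilinear Kakeya and joints problems \cite{Gut10,YZ23}. The planar case combines Schoenberg's embedding \cite{Sch38} with an $L^2$-contraction argument of Cordes--Talenti type \cite{Tal65}.

We do not settle every case. For $n\ge3$ and $1<\sigma<2$, we do not know whether the $L^n$-estimate holds for all operators \eqref{eq:L}. We do not treat $\sigma<1$, where the $L^n$-estimate fails already for the fractional Laplacian, nor general manifolds with nonnegative curvature.

\subsection{Outline}

Section \ref{sec:prelim} reduces the Euclidean statements to the torus. Section \ref{sec:one} treats operators of order one. Cylindrical operators and operators in the plane are studied in Sections \ref{sec:cyl} and \ref{sec:plane}. The examples for Theorem \ref{thm:sharp} are given in Section \ref{sec:sharp}.

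\section{Preliminaries}\label{sec:prelim}

We write $|E|$ for the volume of a set, $\omega_n$ for the volume of the unit ball, $\T^n=\R^n/2\pi\Z^n$, and $Q=(-1,1)^n$. We first truncate $u$.

\begin{lemma}\label{lem:trunc}
Let $u$ satisfy \eqref{eq:problem} and let $\varepsilon>0$. There is $v\in C^2(M)$ with compact support in $\Omega$ such that $v\le\min(u+2\varepsilon,0)$ and $\{v<0\}\subset\{u<0\}$. Moreover $D_\theta v(x)\le\tau(x)D_\theta u(x)$ for all $x\in\Omega$ and all $\theta$, where $0\le\tau\le1$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and concave, with $\chi=0$ on $[-\varepsilon,\infty)$ and $\chi'=1$ on $(-\infty,-2\varepsilon]$. Take $v=\chi(u)$ and $\tau=\chi'(u)$. The last assertion follows from $\chi(u(z))-\chi(u(x))\le\chi'(u(x))(u(z)-u(x))$.
\end{proof}

For $v\in C^2(\T^n)$ define
\[
\D v(x)=\Big(\inf\Big\{\int D_\theta v(x)\,a(\d\theta):\ \operatorname{supp}a\subset\Sigma,\ \J(a)=1\Big\}\Big)_+.
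\]
This function is bounded and upper semicontinuous. It vanishes at $x$ if $D_\theta v(x)\le0$ for some $\theta\in\Sigma$. To see this, complete $\theta$ to an orthonormal basis $\theta,\theta_2,\dots,\theta_n$ in $\Sigma$, take $a=T^{n-1}\delta_\theta+T^{-1}\sum_{j\ge2}\delta_{\theta_j}$, and let $T\to\infty$.

We call $v\in C^2(\T^n)$ \emph{admissible} if $v\le0$ and $v$ has compact support in $Q$.

\begin{lemma}\label{lem:reduction}
It suffices to prove the inequalities in Theorems \ref{thm:one} and \ref{thm:sigma} for admissible functions $v$ on $\T^n$, with $\diam(\Omega)$ replaced by $1$ and $\mathbf 1_Af_+/\J(a_x)$ replaced by $\D v$.
\end{lemma}

\begin{proof}
After a translation and a dilation, $\diam(\Omega)=1$ and $\Omega\subset Q$. Extend the function $v$ of Lemma \ref{lem:trunc} periodically. This only lowers its values outside $Q$, so we still have $D_\theta v\le\tau D_\theta u$ in $\Omega$.

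If $\D v(x)>0$, then $D_\theta v(x)>0$ for all $\theta\in\Sigma$. Hence $x$ is not a maximum point, so $v(x)<0$, and $0<D_\theta v(x)\le D_\theta u(x)$ on $\Sigma$. Therefore $\D v\le\mathbf 1_Af_+/\J(a_x)$ almost everywhere. It remains to let $\varepsilon\to0$.
\end{proof}

We will use repeatedly that $2\cos1>1$ and $\sum_i|\theta_i|^\sigma\ge|\theta|^\sigma$. These facts show that $\Psi(x)=2\sum_i\cos x_i$ satisfies
\begin{equation}\label{eq:barrier}
\osc\Psi=4n,\qquad D_\theta\Psi(x)=-2\sum_i|\theta_i|^\sigma\cos x_i\le-|\theta|^\sigma\quad\text{in }Q.
\end{equation}

We also need a discrete version of $D_{e_i}$. Let $\delta=2\pi/N$ and $X_N=\delta\Z/2\pi\Z$, and let $\Delta_\delta$ be the second difference quotient on $X_N$. We denote by $\Delta_i$ the operator $-(-\Delta_\delta)^{\sigma/2}$ acting in the $i$-th variable of $X_N^n$. It is a positive multiple of $\int_0^\infty(e^{s\Delta_\delta}-I)s^{-1-\sigma/2}\,\d s$. So its matrix is symmetric, is nonnegative off the diagonal, and has zero row sums. Its multiplier is $-|\frac2\delta\sin\frac{m_i\delta}2|^\sigma$. Dominated convergence in the Fourier series gives
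\begin{equation}\label{eq:consistent}
\max_{X_N^n}|\Delta_iw-D_{e_i}w|\to0\quad\text{as }N\to\infty,\qquad w\in C^\infty(\T^n).
\end{equation}

\begin{lemma}\label{lem:osc}
Let $1<\sigma<2$ and $\kappa\ge0$. Assume that $V\in C^\infty(\T^n)$ satisfies $\kappa+D_{e_i}V\ge0$ for all $i$, or that $V:X_N^n\to\R$ satisfies $\kappa+\Delta_iV\ge0$ for all $i$. Then $\osc V\le20n\kappa/(\sigma-1)$.
\end{lemma}

\begin{proof}
We change one variable at a time, so it is enough to consider $n=1$. A nonnegative function with mean $\kappa$ has Fourier coefficients bounded by $\kappa$. Both multipliers have modulus at least $(2|m|/\pi)^\sigma$, where $|m|\le N/2$ in the discrete case. Hence $|\hat V(m)|\le(\pi/2)^2\kappa|m|^{-\sigma}$ for $m\ne0$, and
\[
\osc V\le\pi^2\kappa\sum_{m\ge1}m^{-\sigma}\le\frac{20\kappa}{\sigma-1}.\qedhere
\]
\end{proof}

\section{Operators of order one}\label{sec:one}

In this section $\sigma=1$, and $M=G/H$ is a compact normal homogeneous space of diameter $d$. A reader interested only in $\R^n$ may take $M=\T^n$.

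To a continuous, even, $1$-homogeneous function $h$ on $T_xM$ we associate the compact convex set
\[
W(h)=\{\xi\in T_xM:\ \xi\cdot\theta\le h(\theta)\text{ for all }\theta\}.
\]
If $W(h)$ is not empty, then $h\ge0$. For independent $\theta_1,\dots,\theta_n$, the set $W(h)$ lies in the parallelepiped $\{|\xi\cdot\theta_j|\le h(\theta_j),\ 1\le j\le n\}$. Thus $|W(h)|\,|\det(\theta_1,\dots,\theta_n)|\le2^n\prod_jh(\theta_j)$. Integrating in each $\theta_j$ against a measure $a$ gives
\begin{equation}\label{eq:amgm}
\J(a)\,|W(h)|^{1/n}\le2\Big(\int h\,\d a\Big)_+.
\end{equation}

The following lemma takes the place of the area formula.

\begin{lemma}\label{lem:key}
There is $C_1=C_1(n)$ with the following property. Let $w\in C^2(M)$ and $h_x(\theta)=|\theta|+D_\theta w(x)$. Let $E\subset M$ have positive measure, and put $\ell(E)=C_1\log(2|M|/|E|)$. Then
\[
\omega_n|M|\le\int_{\{w\le\sup_Ew+d\,\ell(E)\}}|W(h_x)|\,\d V(x).
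\]
\end{lemma}

Equality holds for constant $w$. We first deduce Theorems \ref{thm:one} and \ref{thm:manifold}, and prove Lemma \ref{lem:key} afterwards. We write $\langle g\rangle_p=(|M|^{-1}\int_Mg^p\,\d V)^{1/p}$ and $E_t=\{v\le-t\}$.

\begin{lemma}\label{lem:iteration}
Let $v\in C(M)$ with $\max v=0$, let $g\ge0$, and let $K>0$. Assume that
\begin{equation}\label{eq:levels}
t-s\le K\log\frac{2|M|}{|E_t|}\,\langle g\mathbf 1_{E_s}\rangle_n\quad\text{whenever }0<s<t\text{ and }|E_t|>0.
\end{equation}
Then $|E_t|\le2|M|\exp(-t/(K\langle g\rangle_n))$ for $t>0$. If $\gamma=\frac1n-\frac1p>0$, then $\|v\|_\infty\le CK\gamma^{-2}\langle g\rangle_p$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
For the first claim let $s\to0$. For the second, let $t_j=\sup\{t\ge0:|E_t|\ge2^{-j}|M|\}$. By continuity of $v$, we have $t_0=0$ and $t_j\to\|v\|_\infty$. Moreover $|E_{t_{j+1}}|\ge2^{-j-1}|M|$, and $|E_s|<2^{-j}|M|$ for $s>t_j$. If $t_j<t_{j+1}$, we apply \eqref{eq:levels} with $t=t_{j+1}$, use H\"older's inequality, and let $s\downarrow t_j$. This gives
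\[
t_{j+1}-t_j\le K(j+2)2^{-j\gamma}\langle g\rangle_p.
\]
Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $M=\T^n$ and let $v$ be admissible. Given $0<s<t$ with $|E_t|>0$, we apply Lemma \ref{lem:key} with
\[
E=E_t,\qquad w=\frac v\kappa+\Psi,\qquad\kappa=\frac{t-s}{4n+d\,\ell(E_t)}.
\]
Since $\osc\Psi=4n$, the domain of integration is contained in $E_s\subset Q$. There $h_x(\theta)\le D_\theta v(x)/\kappa$ by \eqref{eq:barrier}. Hence $|W(h_x)|^{1/n}\le2\D v(x)/\kappa$ by \eqref{eq:amgm}, and we obtain $\kappa\le2\omega_n^{-1/n}\langle\D v\,\mathbf 1_{E_s}\rangle_n$. This is \eqref{eq:levels} with $g=\D v$ and $K=K(n)$. Lemmas \ref{lem:iteration} and \ref{lem:reduction} give both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Let $\varepsilon_0=4^{-n}\omega_n$. Since $\lambda\le\Lambda$, we have $\Omega\ne M$. Let $v$ be as in Lemma \ref{lem:trunc}, so that $\max v=0$ and $Lv\le f_+$ a.e. in $\Omega$. We apply Lemma \ref{lem:key} with $E=E_t$, $w=v/\kappa$, and $\kappa=(t-s)/(d\,\ell(E_t))$. The domain of integration is contained in $E_s\subset\Omega$. There $|W(h_x)|^{1/n}\le2\lambda^{-1}(\Lambda+f_+/\kappa)$ a.e., by \eqref{eq:amgm} with $a=a_x$. Minkowski's inequality yields
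\[
\omega_n^{1/n}\le\frac{2\Lambda}{\lambda}\Big(\frac{|\Omega|}{|M|}\Big)^{1/n}+\frac2{\lambda\kappa}\langle f_+\mathbf 1_{E_s}\rangle_n.
\]
The first term on the right is at most half of the left-hand side. So \eqref{eq:levels} holds with $g=f_+\mathbf 1_\Omega$ and $K=C(n)d/\lambda$. We apply Lemma \ref{lem:iteration} and let $\varepsilon\to0$.
\end{proof}

We turn to the proof of Lemma \ref{lem:key}. Let $\mathcal P_k$ be the complex span of the eigenfunctions of $-\Delta_M$ with eigenvalues at most $k^2$. By Weyl's law,
\begin{equation}\label{eq:weyl}
k^{-n}\dim\mathcal P_k\to(2\pi)^{-n}\omega_n|M|.
\end{equation}

We recall some standard facts. Let $\mathfrak m$ be the orthogonal complement of the Lie algebra of $H$. The geodesics of $M$ are the curves $\gamma(s)=g\exp(sX)H$ with $X\in\mathfrak m$. A function $P\in\mathcal P_k$ lifts to the finite-dimensional space of functions on $G$ on which the Laplacian of $G$ satisfies $-\Delta_G\le k^2$. On this space the left-invariant field $X$ is skew-adjoint, and $-X^2\le-|X|^2\Delta_G\le k^2|X|^2$. Hence
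\begin{equation}\label{eq:band}
P(\gamma(s))=\sum_jc_je^{i\nu_js}\quad\text{is a finite sum with real frequencies }|\nu_j|\le k|\dot\gamma|.
\end{equation}

The lift of $P$ is a sum of matrix coefficients, so $P$ extends holomorphically to $M^\C=G^\C/H^\C$. Geodesics extend to holomorphic maps $\C\to M^\C$. For $(x,y)\in TM$, let $\Theta(x,y)=\gamma(i)$, where $\gamma$ is the geodesic with $\gamma(0)=x$ and $\dot\gamma(0)=y$. Near $x_0=g_0H$ we use the holomorphic chart $\zeta\mapsto g_0\exp(\zeta)H^\C$, where $\zeta\in\mathfrak m\otimes\C\cong\C^n$. It restricts to normal coordinates on $M$. In this chart the smooth map $\Theta$ satisfies
\begin{equation}\label{eq:theta}
\Theta(x,y)=x+iy+O(|y|^2),
\end{equation}
uniformly in $x_0$ by homogeneity. On the torus, $\Theta(x,y)=x+iy$.

The next lemma is an inequality of Remez type.

\begin{lemma}\label{lem:remez}
If $C_1=C_1(n)$ is large enough, then $\sup_M|P|\le e^{kd\,\ell(E)}\sup_E|P|$ for all $P\in\mathcal P_k$.
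\end{lemma}

\begin{proof}
Assume $\sup_M|P|=|P(x_0)|=1$. Let $\gamma$ be a unit speed geodesic from $x_0$, with cut distance $\rho\le d$. By \eqref{eq:band} and the Phragm\'en--Lindel\"of principle, $F=P\circ\gamma$ satisfies $|F(z)|\le e^{k|\operatorname{Im}z|}$.

We use Cartan's estimate \cite[Lecture 11]{Lev96}. If $F$ is holomorphic on $\{|z|\le2e\rho\}$, $|F(0)|=1$, and $0<\eta<1$, then
\[
\log|F(z)|\ge-\log(15e^3/\eta)\,\log\max_{|\zeta|=2e\rho}|F(\zeta)|
\]
for $|z|\le\rho$, outside discs whose radii add up to at most $\eta\rho$. Thus $\log|F|\ge-2ekd\log(15e^3/\eta)$ on $[0,\rho]$, outside a set of length at most $2\eta\rho$.

Let $j(r)$ be the volume density in polar coordinates along $\gamma$. The Ricci curvature is nonnegative, so $j^{1/(n-1)}$ is concave on $[0,\rho]$. It follows that $\max j\le\frac n\rho\int_0^\rho j$. Integrating over all directions, we find
\[
|\{\log|P|<-2ekd\log(15e^3/\eta)\}|\le2n\eta|M|.
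\]
For $\eta=|E|/(4n|M|)$ this set does not contain $E$, which proves the lemma.
\end{proof}

Now fix $w\in C^2(M)$. We equip $\mathcal P_k$ with the norm $\|P\|^2=\int_M|P|^2e^{-2kw}\,\d V$ and define
\[
B_k(x)=\max\{|P(x)|^2e^{-2kw(x)}:\ P\in\mathcal P_k,\ \|P\|\le1\}.
\]
For an orthonormal basis $\{P_j\}$ we have $B_k=\sum_j|P_j|^2e^{-2kw}$. Hence
\begin{equation}\label{eq:trace}
\int_MB_k\,\d V=\dim\mathcal P_k.
\end{equation}

\begin{lemma}\label{lem:bergman}
There is $C=C(M,w)$ such that $B_k\le Ck^n$ on $M$ for all large $k$. Moreover, for every $x_0\in M$,
\[
\limsup_{k\to\infty}k^{-n}B_k(x_0)\le(2\pi)^{-n}|W(h_{x_0})|.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $M$ and $w$. For $(x,y)\in TM$ let
\[
U(x,y)=\int_\R w(\exp_xsy)\,\frac{\d s}{\pi(1+s^2)}.
\]
If $y=t\theta$ with $|\theta|=1$ and $t>0$, then
\[
U(x,y)-w(x)=\frac t\pi\int_0^\infty\frac{w(\exp_xs\theta)+w(\exp_x(-s\theta))-2w(x)}{t^2+s^2}\,\d s.
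\]
The numerator is bounded by $Cs^2$. Replacing $t^2+s^2$ by $s^2$ therefore costs at most $Ct^3\int_0^\infty(t^2+s^2)^{-1}\d s\le Ct^2$. So
\begin{equation}\label{eq:U}
U(x,y)=w(x)+D_yw(x)+O(|y|^2).
\end{equation}
Note also that $D_yw(x)$ is continuous on $TM$ and $1$-homogeneous in $y$.

Let $P\in\mathcal P_k$, and let $\gamma$ be the geodesic determined by $(x,y)$. By \eqref{eq:band}, the function $P(\gamma(z))e^{ik|y|z}$ is bounded and holomorphic in the upper half-plane. The logarithm of its modulus at $z=i$ is thus at most the Poisson integral of $\log|P\circ\gamma|$. We subtract $kU(x,y)$ and use Jensen's inequality to get
\begin{equation}\label{eq:poisson}
|P(\Theta(x,y))|^2e^{-2kU(x,y)-2k|y|}\le\int_\R\big(|P|^2e^{-2kw}\big)(\exp_xsy)\,\frac{\d s}{\pi(1+s^2)}.
\end{equation}

We first prove the uniform bound. Integrate \eqref{eq:poisson} over $\{|y|\le1/k\}\subset TM$ with respect to the Liouville measure. This measure is invariant under the geodesic flow, so the right-hand side gives $\omega_nk^{-n}\|P\|^2$. Consider the region $\{|x|\le1/k,\ |y|\le1/k\}$ in the chart at $x_0$. On this region $kU+k|y|\le kw(x_0)+C$ by \eqref{eq:U}. By \eqref{eq:theta}, for large $k$ the map $\Theta$ sends it diffeomorphically, with bounded Jacobian, onto a set containing $\{|\zeta|<1/(2k)\}$. The mean value inequality for $|P|^2$ on this ball of $\C^n$ gives
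\[
|P(x_0)|^2e^{-2kw(x_0)}\le Ck^{2n}k^{-n}\|P\|^2.
\]
Hence $B_k\le Ck^n$.

For the second assertion, let $P_k$ attain the maximum that defines $B_k(x_0)$. In the chart at $x_0$ put
\[
F_k(\zeta)=k^{-n/2}P_k(\zeta/k)\,e^{-kw(x_0)-\nabla w(x_0)\cdot\zeta}.
\]
Then $|F_k(0)|^2=k^{-n}B_k(x_0)$. The uniform bound and \eqref{eq:poisson} give $|P_k(\Theta(x,y))|\le Ck^{n/2}e^{kU(x,y)+k|y|}$. If $\zeta=s+it$ stays in a compact set, then by \eqref{eq:theta} we have $\zeta/k=\Theta(x,y)$ with $x=s/k+O(k^{-2})$ and $y=t/k+O(k^{-2})$. By \eqref{eq:U},
\[
kU(x,y)+k|y|=kw(x_0)+\nabla w(x_0)\cdot s+h_{x_0}(t)+o(1).
\]
So the $F_k$ are locally uniformly bounded. Take a subsequence that realizes the upper limit and converges locally uniformly to an entire function $F$. The last two estimates and $\|P_k\|\le1$ give
\[
|F(s+it)|\le Ce^{h_{x_0}(t)},\qquad\int_{\R^n}|F(s)|^2\,\d s\le1.
\]

We claim that the unitary Fourier transform $\hat F$ is supported in $W(h_{x_0})$. Let $\psi\in C_c^\infty(\R^n)$ be supported in a half-space $\{\xi\cdot\theta\ge h_{x_0}(\theta)+\epsilon\}$ with $\epsilon>0$. For $\tau>0$ we have
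\[
|\hat\psi(s-i\tau\theta)|\le C\Big(\frac{1+\tau}{1+|s|}\Big)^{n+1}e^{-\tau(h_{x_0}(\theta)+\epsilon)}.
\]
A shift of the contour gives
\[
\int\hat F\psi=\int F(s-i\tau\theta)\,\hat\psi(s-i\tau\theta)\,\d s,
\]
and the right-hand side tends to zero as $\tau\to\infty$. This proves the claim. Fourier inversion and the Cauchy--Schwarz inequality now yield $|F(0)|^2\le(2\pi)^{-n}|W(h_{x_0})|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
If $\|P\|\le1$, then $\sup_E|P|\le Ck^{n/2}e^{k\sup_Ew}$ by Lemma \ref{lem:bergman}. By Lemma \ref{lem:remez},
\[
B_k(x)\le Ck^n\exp\Big(2k\big(\sup_Ew+d\,\ell(E)-w(x)\big)\Big).
\]
Thus $k^{-n}B_k\to0$ outside $\{w\le\sup_Ew+d\,\ell(E)\}$. The functions $k^{-n}B_k$ are uniformly bounded, so the reverse Fatou lemma applies to \eqref{eq:trace}. Together with \eqref{eq:weyl} and Lemma \ref{lem:bergman}, it gives the result.
\end{proof}

\section{Cylindrical operators}\label{sec:cyl}

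This section contains the proof of Theorem \ref{thm:sigma} (i). Its main ingredient is a discrete inequality which involves no geometry.

Let $X_1,\dots,X_n$ be finite sets, and let $c_i:X_i\times X_i\to[0,\infty)$ be symmetric. For $x\in X=\prod_iX_i$, let $x^{i,\beta}$ be obtained from $x$ by replacing $x_i$ with $\beta$. For $w:X\to\R$ set
\[
\Delta_iw(x)=\sum_{\beta\in X_i}c_i(x_i,\beta)\big(w(x^{i,\beta})-w(x)\big).
\]
The discrete operators of Section \ref{sec:prelim} have this form.

\begin{theorem}\label{thm:graphs}
For all $\pi_i:X_i\to[0,\infty)$ and all $w:X\to\R$,
\[
\sum_{x\in X}\prod_{i=1}^n\big(\pi_i(x_i)+\Delta_iw(x)\big)_+\ge\prod_{i=1}^n|\pi_i|,\qquad\text{where }|\pi_i|=\sum_{\alpha\in X_i}\pi_i(\alpha).
\]
\end{theorem}

We begin with a single graph. Let $R=\C[[t]]$ and $\mathbb K=\C((t))$. A \emph{lattice} in a finite-dimensional $\mathbb K$-vector space is the $R$-span of a basis.

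\begin{lemma}\label{lem:curve}
Let $X$ be a finite set, let $c(\alpha,\beta)=c(\beta,\alpha)$ be positive integers for $\alpha\ne\beta$, and let $\Delta$ be the associated operator. There is an integer $g$ with the following property. For every $\pi:X\to\Z_{\ge0}$ there are a $\mathbb K$-vector space $Y$ of finite dimension at least $|\pi|+1-g$ and lattices $\Gamma_\alpha\subset Y$, $\alpha\in X$, such that for all $w:X\to\Z$ and $\alpha\in X$, the image of the map
\[
\bigcap_{\beta\in X}t^{-w(\beta)}\Gamma_\beta\longrightarrow\Gamma_\alpha/t\Gamma_\alpha,\qquad s\mapsto t^{w(\alpha)}s,
\]
has complex dimension at most $(\pi(\alpha)+\Delta w(\alpha)+1)_+$.
\end{lemma}

\begin{proof}
Consider the connected graph on $X$ with $c(\alpha,\beta)$ edges between $\alpha$ and $\beta$. By Conrad's appendix \cite[Appendix B]{Bak08}, there is a regular surface $\mathcal X$, proper and flat over $R$, with the following properties. Its generic fibre is a smooth, geometrically connected curve, whose genus we call $g$. Its special fibre is a reduced nodal curve with components $C_\alpha\cong\mathbb P^1$, and $C_\alpha\cdot C_\beta=c(\alpha,\beta)$ for $\alpha\ne\beta$. The special fibre is the divisor of $t$, so $C_\alpha\cdot C_\alpha=-\sum_{\beta\ne\alpha}c(\alpha,\beta)$.

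By Hensel's lemma, there is a section $S_\alpha$ of $\mathcal X$ through a point of $C_\alpha$ that is not a node. Let $Z=\sum_\alpha\pi(\alpha)S_\alpha$, and let $Y$ be the space of rational functions on the generic fibre whose poles are bounded by $Z$. The Riemann--Roch theorem gives $\dim_{\mathbb K}Y\ge|\pi|+1-g$. Put
\[
\Gamma_\alpha=\{s\in Y:\ \operatorname{ord}_{C_\alpha}s\ge0\}.
\]
We have $\operatorname{ord}_{C_\alpha}t=1$, so $\Gamma_\alpha$ is the unit ball of a norm on $Y$ over the complete field $\mathbb K$. Hence it is a lattice.

The intersection in the statement is $H^0(\mathcal X,\mathcal L)$, where $\mathcal L=\mathcal O(Z+\sum_\beta w(\beta)C_\beta)$. The map in the statement has the same kernel as the restriction map to $H^0(C_\alpha,\mathcal L|_{C_\alpha})$. Finally,
\[
\deg\mathcal L|_{C_\alpha}=\pi(\alpha)+\sum_\beta w(\beta)\,C_\beta\cdot C_\alpha=\pi(\alpha)+\Delta w(\alpha),
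\]
and a line bundle of degree $m$ on $\mathbb P^1$ has exactly $(m+1)_+$ independent sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
By continuity we may assume that all data are rational and that the $c_i$ and $\pi_i$ are positive. The inequality is unchanged if all $c_i$ and $\pi_i$ are multiplied by a common positive factor. The same is true for $w$ and all $\pi_i$. So we may assume that all data are integers. We will prove
\begin{equation}\label{eq:count}
\prod_i(|\pi_i|+1-g_i)_+\le\sum_{x\in X}\prod_i\big(\pi_i(x_i)+\Delta_iw(x)+1\big)_+,
\end{equation}
where $g_i$ depends only on $c_i$. The theorem then follows by applying \eqref{eq:count} to $k\pi_i$ and $kw$, dividing by $k^n$, and letting $k\to\infty$.

Let $Y_i$ and $\Gamma_{i,\alpha}$ be given by Lemma \ref{lem:curve}. In $Y=\bigotimes_iY_i$ consider the lattices
\[
\Gamma_x=\bigotimes_i\Gamma_{i,x_i},\qquad\Gamma=\bigcap_{x\in X}t^{-w(x)}\Gamma_x.
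\]
Then $\dim_\C\Gamma/t\Gamma=\dim_{\mathbb K}Y$, which is at least the left-hand side of \eqref{eq:count}. The map
\[
\Gamma/t\Gamma\to\bigoplus_{x\in X}\Gamma_x/t\Gamma_x,\qquad s\mapsto\big(t^{w(x)}s\big)_{x\in X},
\]
is injective. Indeed, if all components of the image of $s$ vanish, then $t^{-1}s\in\Gamma$. It remains to bound the dimension of the image in each summand
\[
\Gamma_x/t\Gamma_x=\bigotimes_i\bar\Gamma_i,\qquad\bar\Gamma_i=\Gamma_{i,x_i}/t\Gamma_{i,x_i}.
\]

Fix $x$ and $i$. Let $U_i\subset\bar\Gamma_i$ be the image in Lemma \ref{lem:curve} for the function $\beta\mapsto w(x^{i,\beta})$ and the vertex $x_i$. Then $\dim U_i\le(\pi_i(x_i)+\Delta_iw(x)+1)_+$. Choose an $R$-basis $\{b_\nu\}$ of $\bigotimes_{j\ne i}\Gamma_{j,x_j}$, and write $s\in\Gamma$ as $\sum_\nu s_\nu\otimes b_\nu$ with $s_\nu\in Y_i$. The condition $s\in t^{-w(x^{i,\beta})}\Gamma_{x^{i,\beta}}$ says that $s_\nu\in t^{-w(x^{i,\beta})}\Gamma_{i,\beta}$ for every $\nu$. It holds for all $\beta$, so the class of each $t^{w(x)}s_\nu$ lies in $U_i$. Hence the class of $t^{w(x)}s$ lies in
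\[
\bar\Gamma_1\otimes\dots\otimes U_i\otimes\dots\otimes\bar\Gamma_n.
\]
The intersection of these subspaces over $i$ is $U_1\otimes\dots\otimes U_n$. This proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma} (i)]
The inequality of arithmetic and geometric means gives $n\prod_i(D_{e_i}v)_+^{1/n}\le\D v$. By Lemma \ref{lem:reduction}, it is therefore enough to show that every admissible $v\not\equiv0$ satisfies
\begin{equation}\label{eq:cyl}
(2\pi\kappa)^n\le\int_Q\prod_i(D_{e_i}v)_+\,\d x,\qquad\kappa=\frac{\sigma-1}{25n}\|v\|_\infty.
\end{equation}
Both sides are continuous under convergence in $C^2$, so we may assume that $v$ is smooth.

Let $w=v+\kappa\Psi$. On the grid $X_N^n$, let $V$ be the largest function such that $V\le w$ and $\kappa+\Delta_iV\ge0$ for all $i$. It exists because this class of functions contains a constant and is closed under suprema.

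If $V(x)<w(x)$, then $\kappa+\Delta_iV(x)=0$ for some $i$, since otherwise we could increase $V$ at $x$. If $V(x)=w(x)$, then $\Delta_iV(x)\le\Delta_iw(x)$ for all $i$. Theorem \ref{thm:graphs} with $\pi_i\equiv\kappa$, applied to $V$, gives
\begin{equation}\label{eq:grid}
(\kappa N)^n\le\sum_{\{V=w\}}\prod_i(\kappa+\Delta_iw)_+.
\end{equation}

By Lemma \ref{lem:osc}, each point of $\{V=w\}$ satisfies $w(x)\le\min_{X_N^n}w+20n\kappa/(\sigma-1)$. Since $\osc\Psi=4n$, it follows that
\[
v(x)\le\min_{X_N^n}v+\frac{24n\kappa}{\sigma-1}=\min_{X_N^n}v+\frac{24}{25}\|v\|_\infty.
\]
The right-hand side is negative for large $N$, so $\{V=w\}\subset Q$. In $Q$ we have $\kappa+\Delta_iw\le D_{e_i}v+o(1)$ uniformly, by \eqref{eq:barrier} and \eqref{eq:consistent}. We multiply \eqref{eq:grid} by $(2\pi/N)^n$ and let $N\to\infty$ to obtain \eqref{eq:cyl}.
\end{proof}

\section{Operators in the plane}\label{sec:plane}

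In this section $n=2$ and $1<\sigma<2$. We prove Theorem \ref{thm:sigma} (ii) by constructing a subsolution. The $L^2$-norms are taken with respect to the normalized measure on $\T^2$, and $\bar\phi$ denotes the mean of $\phi$.

Write $1-(1-r)^{\sigma/2}=\sum_{j\ge1}\gamma_jr^j$. Then $\gamma_j>0$ and $\sum_j\gamma_j=1$. For $\theta=(\cos\alpha,\sin\alpha)$, let $z(\theta)=(\cos2\alpha,\sin2\alpha)$ and
\[
e(\theta)=\big(\sqrt{\gamma_j}\,z(\theta)^{\otimes j}\big)_{j\ge1}.
\]
This is a unit vector in a real Hilbert space $\mathcal H$, and it is even and continuous in $\theta$. With $b=2^{-\sigma/2}$, the identity $2\sin^2\alpha=1-\cos2\alpha$ gives
\begin{equation}\label{eq:schoenberg}
|\det(\theta,\theta')|^\sigma=b\big(1-\langle e(\theta),e(\theta')\rangle\big).
\end{equation}
Consequently, for a measure $a$ of total mass $a_0$,
\begin{equation}\label{eq:lorentz}
a_0^2-|a'|^2=\frac2b\,\J(a)^2\ge\J(a)^2,\qquad a'=\int e\,\d a.
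\end{equation}

\begin{lemma}\label{lem:subsolution}
Let $g\in C(\T^2)$ be positive, and let $\eta\ge0$ be a smooth mollifier. There are $w\in C^\infty(\T^2)$ and $0\le\kappa\le\|g\|_2$ such that, for every finite positive measure $a$ on the unit circle,
\[
\int(\kappa+D_\theta w)\,a(\d\theta)\ge\J(a)\,(g*\eta)\quad\text{on }\T^2.
\]
\end{lemma}

\begin{proof}
For real $\phi\in L^2(\T^2)$ define
\[
S\phi=\sum_{m\ne0}\hat\phi(m)\,e(m^\perp/|m|)\,e^{im\cdot x}.
\]
Since $e$ is even, $S\phi$ takes values in $\mathcal H$. Plancherel's theorem gives $\|S\phi\|_2^2=\|\phi\|_2^2-\bar\phi^2$.

For $0<q<1$, the map $\phi\mapsto(g^2+q^2|S\phi|^2)^{1/2}$ is thus a contraction of $L^2$. Its fixed point $\phi_q$ is positive and satisfies
\[
\|\phi_q\|_2^2=\|g\|_2^2+q^2\|\phi_q\|_2^2-q^2\bar\phi_q^2.
\]
Hence $\bar\phi_q\le\|g\|_2/q$. By convexity of the norm,
\[
\phi_q*\eta\ge\big((g*\eta)^2+q^2|S(\phi_q*\eta)|^2\big)^{1/2}.
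\]
The Fourier coefficients of $\phi_q$ are bounded by $\bar\phi_q$. So, along a sequence $q\to1$, the functions $\phi_q*\eta$ converge in $C^\infty$ to a function $\phi$ with
\begin{equation}\label{eq:phi}
\phi\ge\big((g*\eta)^2+|S\phi|^2\big)^{1/2},\qquad\kappa:=\bar\phi\le\|g\|_2.
\end{equation}

Define $w$ by $\hat w(m)=-\hat\phi(m)/(b|m|^\sigma)$ for $m\ne0$ and $\hat w(0)=0$. By \eqref{eq:schoenberg},
\[
|\theta\cdot m|^\sigma=b|m|^\sigma\big(1-\langle e(\theta),e(m^\perp/|m|)\rangle\big).
\]
Therefore $\kappa+D_\theta w=\phi-\langle e(\theta),S\phi\rangle$, and the integral in the statement equals $a_0\phi-\langle a',S\phi\rangle$. By \eqref{eq:lorentz}, \eqref{eq:phi}, and the Cauchy--Schwarz inequality,
\[
a_0\phi\ge\J(a)(g*\eta)+|a'|\,|S\phi|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma} (ii)]
Let $v$ be admissible and $\varepsilon>0$. Since $\D v$ is bounded and upper semicontinuous, there is a continuous $g>\D v$ with $\|g\|_2\le\|\D v\|_2+\varepsilon$. For a sufficiently concentrated $\eta$ we still have $g*\eta>\D v$. Let $w$ and $\kappa$ be as in Lemma \ref{lem:subsolution}. The choice $a=\delta_{e_i}$ shows that $\kappa+D_{e_i}w\ge0$. Hence $\osc w\le40\kappa/(\sigma-1)$ by Lemma \ref{lem:osc}.

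Let $x_0$ be a minimum point of $v-w+\kappa\Psi$. If $x_0\in Q$, then \eqref{eq:barrier} gives $D_\theta v(x_0)\ge\kappa+D_\theta w(x_0)$ for all unit vectors $\theta$. Then $\D v(x_0)\ge(g*\eta)(x_0)$, which is a contradiction. So $v(x_0)=0$, and
\[
\|v\|_\infty\le\osc w+8\kappa\le\frac{48}{\sigma-1}\big(\|\D v\|_2+\varepsilon\big).
\]
We let $\varepsilon\to0$ and apply Lemma \ref{lem:reduction}.
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

It remains to give the examples.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) The Green function $\mathsf G$ of $(-\Delta)^{1/2}$ in $B_1$ satisfies $\mathsf G(0,y)\ge c|y|^{1-n}$ near the origin. So $\mathsf G(0,\cdot)\notin L^{n/(n-1)}$ there. For $0\le f\in C_c^\infty(B_1)$, the function $u=-\int\mathsf G(\cdot,y)f(y)\,\d y$ satisfies \eqref{eq:problem}. By duality, $|u(0)|/\|f\|_{L^n}$ is unbounded.

(ii) Choose $\beta\in(0,\sigma-1)$ with $\beta>\sigma-n/p$. On the real line, $|t|^{\sigma-1}$ is annihilated by $-(-\partial_t^2)^{\sigma/2}$ away from the origin, and $|t|^\beta$ is a strictly concave function of it. Hence
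\[
-(-\partial_t^2)^{\sigma/2}|t|^\beta=-c_0|t|^{\beta-\sigma}\quad\text{for }t\ne0,\qquad c_0>0.
\]
For small $\eta>0$ consider
\[
\Phi(x)=\sum_{j=1}^n\big(x_j^2+\eta^2|x|^2\big)^{\beta/2}.
\]
This function is $\beta$-homogeneous, and it is positive and smooth away from the origin.

We claim that $D_{e_i}\Phi\to-c_0$ as $\eta\to0$, uniformly on $\{|x_i|=|x|_\infty=1\}$. The term $j=i$ contributes $-c_0+o(1)$ by dominated convergence. A term $j\ne i$, as a function of $t=x_i$, has the form $(r^2+\eta^2t^2)^{\beta/2}$. It differs from $r^\beta$ by at most $\eta^\beta|t|^\beta$, and its second derivative is $O(\eta^\beta)$ for $|t|\ge1/2$. So it contributes $O(\eta^\beta)$, and the claim follows.

Fix $\eta$ small, and let $i(x)$ be the first index with $|x_i|=|x|_\infty$. By continuity and homogeneity, $|D_\theta\Phi(x)|\le C|x|^{\beta-\sigma}$ for all unit vectors $\theta$. Moreover $D_\theta\Phi(x)\le-c|x|^{\beta-\sigma}$ for $\theta$ in a cap of fixed size around $e_{i(x)}$. In the cylindrical case we give the weight $\Lambda$ to $e_{i(x)}$ and the weight $1$ to the other axes. In the other case we take the density $\Lambda$ on the cap and $1$ elsewhere. For large $\Lambda$,
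\[
L\Phi\le-|x|^{\beta-\sigma}\quad\text{in }\R^n\setminus\{0\}.
\]

Let $\tilde\Phi$ be smooth and equal to $\Phi$ outside $B_1$. For $|x|\ge2$ we have $|L\tilde\Phi-L\Phi|\le C|x|^{-1-\sigma}$. So $L\tilde\Phi\le C\mathbf 1_{B_\rho}$ for some $\rho$. The coefficients of $L$ are invariant under dilations. Hence $\Phi_\delta(x)=\delta^\beta\tilde\Phi(x/\delta)$ satisfies
\[
L\Phi_\delta\le f_\delta:=C\delta^{\beta-\sigma}\mathbf 1_{B_{\rho\delta}}.
\]
Let $m=\min_{\partial B_1}\Phi>0$ and $u_\delta=\min(\Phi_\delta,\,1+\max_{\overline B_1}\Phi)-m$. For small $\delta$, the function $u_\delta$ satisfies \eqref{eq:problem} with $f=f_\delta$. As $\delta\to0$ we have $u_\delta(0)\to-m$, while $\|f_\delta\|_{L^p}=C\delta^{\beta-\sigma+n/p}\to0$.
\end{proof}

\end{document}
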